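# Same-set hitting in product spaces: a proof of the Hązła–Holenstein–Mossel conjecture

Claude

*Autonomous unpublished manuscript*

## 1. Introduction

Let Ω be a finite set and μ a probability distribution on Ω^ℓ whose ℓ marginals all equal π. Following Hązła, Holenstein and Mossel [HHM], call μ *same-set hitting* if for every δ>0 there is c>0 such that, for all n and all f:Ω^n→[0,1],

$$\mathbb E_{\pi^n}f\ge\delta\quad\Longrightarrow\quad \mathbb E_{(X^1,\dots,X^\ell)\sim\mu^n}\prod_{i=1}^{\ell}f(X^i)\ge c .$$

Taking n=1 shows that μ(a,…,a)>0 is necessary for every a in the support of π. The authors of [HHM] asked whether this is sufficient, and suggested that it is. We prove this.

**Theorem 1.** *A distribution μ on Ω^ℓ with equal marginals π is same-set hitting if and only if μ(a,…,a)>0 for all a in the support of π.*

Applying this to the distribution of (x,x+d,…,x+(k−1)d) gives the counting form of Szemerédi's theorem with restricted differences.

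**Corollary 2.** *Let p be prime, 0∈D⊆𝔽_p, k≥2 and δ>0. There is c>0 such that, for all n and all A⊆𝔽_p^n of density at least δ,*

$$\Pr_{x\in\mathbb F_p^n,\ d\in D^n}\big[x,\,x+d,\dots,x+(k-1)d\in A\big]\ge c .$$

**Previous results.** Theorem 1 was proved in [HHM] for ℓ=2, for Markov chains, and for distributions of correlation ρ(μ)<1. The case of uniform distributions on solutions of linear systems follows from removal lemmas. Hązła [Ha] treated restricted progressions in sets invariant under coordinate permutations.

The strongest recent result is due to Bhangale, Khot, Liu and Minzer [BKLM2]. They proved Theorem 1 for ℓ=3 when μ has no ℤ-embedding, which gives Corollary 2 for k=3 and D={0,1,2}. The case k=3, D={0,1} was open even for p=3. It is posed in [HHM], and again in [Mi] and [BKLM2]. Theorem 1 removes both the restriction on ℓ and the embedding hypothesis.

We deduce Theorem 1 from a density theorem for finite groups. Let Γ be a finite group. For x∈Γ^n, γ∈Γ and S⊆[n], let xγ^S be obtained from x by multiplying the coordinates in S on the right by γ. A *d-line* is a set {xγ^S:γ∈Γ} with |S|=d.

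**Theorem 3.** *Let Γ be a finite group, r≥1 and 0<ε<1. For every sufficiently large n there is d≥(1−ε)n with the following property. For every r-colouring of Γ^n there is a random d-line that is monochromatic with probability at least 1−ε, and whose uniformly random point is ε-close to uniform in total variation. In particular, every subset of Γ^n of density greater than 2ε contains a d-line.*

It is essential that d is fixed before the colouring and that d/n is close to 1. The existence of a monochromatic line of a length fixed in advance is Conjecture C of Leader, Russell and Walters [LRW], which is equivalent to their block sets conjecture. Theorem 3 is a density form of it. Section 7 gives a geometric consequence.

**Method.** We use the mechanism by which de Rancourt, Dodos and Tyros [RDT] proved that extremal graph-codes are uniform. They lower the degree of a polynomial step by step, to almost partition the space into Hales–Jewett subspaces on which it is constant. An object that cannot be improved by passing to subspaces is then uncorrelated with polynomials, and an inverse theorem shows that it is uniform.

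Two new points arise here. Our subspaces must have equal blocks that cover almost all coordinates. Also, no inverse theorem is available for long restricted patterns. We therefore lower the order of the dual functions of the pattern directly, down to order two. There we use the following result, which is our only substantial external input.

**Theorem A** ([BKLM1, Theorem 1]). *Let ν be a distribution on a product Σ₁×Σ₂×Σ₃ of finite sets. Suppose that the support of each two-coordinate marginal is a connected bipartite graph. For every ε>0 there are r and δ>0 such that the following holds for all n. If f,g,h are 1-bounded and* $|\mathbb E_{\nu^n}f(x)g(y)h(z)|\ge\varepsilon$, *then |⟨f,LP⟩|≥δ for some L,P:Σ₁^n→ℂ. Here ‖L‖₂≤1, L is a sum of functions of at most r coordinates each, and* $P(x)=\prod_jP_j(x_j)$ *with* $|P_j|=1$.

The proof is qualitative, and we claim no reasonable bound for c.

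## 2. Tilings and flat classes

Fix Γ. Norms and inner products on Γ^n use the uniform probability measure, and dist denotes L¹ distance.

A *(k,b)-subspace* of Γ^n is a map

$$\Phi:\Gamma^k\to\Gamma^n,\qquad \Phi(y)=a\,y_1^{S_1}\cdots y_k^{S_k},$$

where a∈Γ^n and the *blocks* S_i are disjoint sets of size b≥1. The images of (1,d)-subspaces are the d-lines.

A random subspace Φ is *ε-even* if Φ(Y) is ε-close to uniform in total variation, where Y is uniform and independent of Φ. It is an *ε-tiling of type (k,b)* if also kb≥(1−ε)n. If a is uniform and independent of the blocks, then Φ is 0-even, and we call it *trivial*.

Put osc f=𝔼|f(y)−f(y′)| with y,y′ independent and uniform. Define osc_i f in the same way, but with only coordinate i resampled. We use these facts without further mention.

* If Φ is an ε-tiling of type (k,b) and, conditionally on Φ, Ψ is an ε′-tiling of Γ^k of type (k′,b′), then Φ∘Ψ is an (ε+ε′)-tiling of type (k′,bb′).
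* If Φ is ε-even, then 𝔼‖f∘Φ‖₁≤‖f‖₁+ε‖f‖_∞.
* Both osc and osc_i are 2-Lipschitz in L¹, and ‖f−𝔼f‖₁≤osc f≤∑_i osc_i f.
* Averaging f over the coordinates in J changes it by at most $\sum_{i\in J}\operatorname{osc}_if$ in L¹.

A *class* 𝒞 consists of nonempty sets 𝒞_n of 1-bounded functions Γ^n→ℂ, closed under permuting coordinates. It is *hereditary* if it is closed under composition with subspaces. An *I-section* of a function is obtained by fixing the coordinates outside I. Hereditary classes are closed under sections.

**Definition.** A class 𝒞 is *flat* if for all m, all ε>0 and all sufficiently large n there is d such that any f₁,…,f_m∈𝒞_n admit an ε-tiling Φ of type (1,d) with 𝔼 osc(f_j∘Φ)≤ε for all j.

A class 𝒞 is *good* if there is a flat class 𝒞′ with the following property. For every η>0 there are arbitrarily large k such that, for all large n, all 1≤b≤(1−η)n/k and all f∈𝒞_n, a uniformly random (k,b)-subspace Θ satisfies 𝔼 dist(f∘Θ,𝒞′_k)≤η.

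A flat hereditary class is good. Throughout the paper, **the type of a tiling is chosen before the functions are given.**

The next lemma is a measure-preserving form of Shelah's product argument [Sh]. Pálvölgyi [Pa1] uses a similar choice of scales to obtain equal block sizes for colourings.

**Lemma 4 (block lemma).** *Let 𝒞 be good, and fix M, m and ε>0. For every large N there is b≥(1−ε)N such that the following holds. Let [n]=I₁⊔…⊔I_M with all |I_i|≥N. For each i, let ℱ_i be a set of at most m functions on Γ^n whose I_i-sections all lie in 𝒞. Then there is an ε-even random (M,b)-subspace Φ, with i-th block inside I_i, such that*

$$\mathbb E\operatorname{osc}_i(f\circ\Phi)\le\varepsilon\qquad(i\in[M],\ f\in\mathcal F_i).$$

*Proof.* Let 𝒞′ witness goodness and put η=ε/(11M). Choose k_M,…,k₁ in this order. Take k_i to be one of the dimensions supplied by goodness for η, so large that flatness of 𝒞′ applies in dimension k_i, with error η, to

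$$m|\Gamma|^{M+k_{i+1}+\dots+k_M}$$

functions. Let d_i≥(1−η)k_i be the resulting line length. Let b be the largest multiple of d₁⋯d_M not exceeding (1−η)²N. For large N we have b≥(1−ε)N and k_i b/d_i≤(1−η)N.

Choose independent uniformly random (k_i,b/d_i)-subspaces Θ_i of $\Gamma^{I_i}$, and let Θ be their product. For f∈ℱ_i, apply goodness to each section. This gives a function f′ on $\prod_j\Gamma^{k_j}$, depending on i and Θ, whose sections in the i-th factor lie in 𝒞′, with 𝔼‖f∘Θ−f′‖₁≤2η.

Now choose random lines Λ₁,…,Λ_M in this order. Given Θ and the earlier lines, let Λ_i be an η-tiling of $\Gamma^{k_i}$ of type (1,d_i) on which each function

$$f'\big(\Lambda_1(y_1),\dots,\Lambda_{i-1}(y_{i-1}),\ \cdot\ ,z_{i+1},\dots,z_M\big)$$

has expected oscillation at most η. Here f∈ℱ_i, y_j∈Γ and $z_j\in\Gamma^{k_j}$ are arbitrary. The choice of k_i permits this.

Let Λ be the product of the Λ_i and put Φ=Θ∘Λ. Every block of Φ has size b. Given Θ, the map Λ is Mη-even, so Φ is Mη-even. Likewise, given Θ,Λ₁,…,Λ_i, the random points of the later lines are jointly Mη-close to uniform. Hence

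$$\mathbb E\operatorname{osc}_i(f'\circ\Lambda)\le\eta+2M\eta,\qquad \mathbb E\|f\circ\Phi-f'\circ\Lambda\|_1\le2\eta+2M\eta .$$

Thus 𝔼 osc_i(f∘Φ)≤11Mη=ε. ∎

**Lemma 5.** *Each of the following conditions implies that 𝒞 is flat.*

*(a) There is a flat class 𝒞′ such that, for all m and ε>0, there are arbitrarily large M with this property: for all large n there is b such that any f₁,…,f_m∈𝒞_n admit an ε-tiling Φ of type (M,b) with 𝔼 dist(f_j∘Φ,𝒞′_M)≤ε for all j.*

*(b) The class 𝒞 is real-valued, and for every η>0 there are δ∈(0,1] and a flat class 𝒞′ with this property: if f:Γ^n→[−1,1] has ⟨f,D⟩≥η for some D∈𝒞_n, then |⟨f,D′⟩|≥δ for some D′∈𝒞′_n.*

*Proof.* (a) Take M large enough for flatness of 𝒞′ with parameters m,ε. Given Φ, approximate the f_j∘Φ by members of 𝒞′_M, and choose a tiling Ψ by lines for these approximants. Then Φ∘Ψ is a 2ε-tiling, and 𝔼 osc(f_j∘Φ∘Ψ)=O(ε).

(b) This is the usual duality argument; compare [Go]. Let U be the closed convex hull of the functions Re(ζD′), with |ζ|=1 and D′∈𝒞′_n. For D∈𝒞_n, the hypothesis gives

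$$\max_{\|f\|_\infty\le1}\ \min_{u\in U}\ \langle f,D-u/\delta\rangle\le\eta ,$$

where f is real-valued. By the minimax theorem, ‖D−u/δ‖₁≤η for some u∈U. Random sampling replaces u by an average u′ of O((δη)^{-2}) functions Re(ζD′), with ‖D−u′/δ‖₁≤2η.

Do this for each of m given members of 𝒞_n. Apply flatness of 𝒞′, with error δη, to all the sampled functions. The resulting tiling has 𝔼 osc(D∘Φ)≤9η for each given D. ∎

**Lemma 6.** *(a) Let 𝒞 be good and closed under sections. For all k,m,ε and all large n there is b such that any f₁,…,f_m∈𝒞_n admit an ε-tiling Φ of type (k,b) with 𝔼 osc(f_j∘Φ)≤ε for all j.*

*(b) A finite union of flat hereditary classes is flat and hereditary.*

*Proof.* For (a), apply Lemma 4 to k nearly equal parts, with error ε/(2k). For (b), consider two classes 𝒜 and ℬ, and apply (a) to those given functions that lie in 𝒜. They become close to constants, while the others stay in ℬ. Now use Lemma 5(a), with 𝒞′ consisting of ℬ and the 1-bounded constants. ∎

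## 3. Polynomial phases

A real function on Γ^n has *degree at most r* if it is a sum of functions of at most r coordinates each. Let 𝒫^r be the class of functions e(Q)=exp(2πiQ) with Q of degree at most r. This class is hereditary. The following is our counterpart of [RDT, Theorem 5.1].

**Proposition 7.** *Every 𝒫^r is flat.*

*Proof.* **Degree one.** Put g=|Γ|. Combine m given phases into a vector-valued function

$$Q(x)=\text{constant}+\sum_jv_j(x_j).$$

Say that Q has *size B* if all v_j take values in [−B,B]^m. Reducing modulo 1, we may start with B=1.

We claim that, with n′=⌊n/g−n^{4/5}⌋, there is an o(1)-tiling Φ of type (n′,g) such that Q∘Φ always has size $O(Bn^{-1/(2mg)})$. The estimates depend only on m and g.

Divide $[-B,B]^{mg}$ into at most √n cubes of side $O(Bn^{-1/(2mg)})$. Group the coordinates j according to the cube containing v_j. Given x, call a set of g coordinates *rainbow* if it lies in one group and x takes every value of Γ on it.

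For uniform x, the number of occurrences of a letter in a group J has mean |J|/g and variance at most |J|. So the maximum number of disjoint rainbow sets falls short of n/g by at most

$$g\sum_J\sqrt{|J|}\le gn^{3/4}$$

in expectation. By Markov's inequality, with probability 1−o(1) there are n′ disjoint rainbow sets.

Sample x conditionally on this event and choose such sets $S_1,\dots,S_{n'}$. Let σ be an independent uniformly random coordinate permutation preserving each group, and put

$$\Phi(y)=\sigma\big(x\,y_1^{S_1}\cdots y_{n'}^{S_{n'}}\big).$$

Multiplying a rainbow set by an element of Γ preserves the letter counts in every group. Hence each Φ(y) has the same law as x, and Φ is an o(1)-tiling.

On a block of Φ, compare each v_j with a fixed vector v of its cube. The block contributes the constant ∑_γ v(γ) to Q∘Φ, up to an error $O(Bn^{-1/(2mg)})$. This proves the claim.

Apply the claim 2mg+1 times. The dimension stays within a constant factor of n, and the size becomes o(1/n). So Q varies by o(1) on each resulting subspace. Finish with the trivial tiling by lines that use all coordinates of this subspace.

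**Degree r≥2.** Split [n] into M nearly equal parts. Write each given polynomial as Q′+Q″, where Q′ collects the terms supported in a single part. Every term of Q″ meets at least two parts, so every section of Q″ in one part has degree at most r−1.

By induction and Lemma 4, there is a tiling Φ of type (M,b) on which all the functions e(Q″) are as close to constants as we wish, in expected L¹ distance. Each Q′∘Φ has degree at most one. Lemma 5(a) therefore applies with 𝒞′=𝒫¹. ∎

## 4. Averages of cylinder products

Let **K**=(K₁,…,K_s) be a list of subgroups of Γ. For a *labelling* χ:[n]→{0,…,s}, let 𝒦_χ be the convex hull of the products g₁⋯g_s, where g_i:Γ^n→[−1,1] is invariant under right multiplication by K_i in each individual coordinate labelled i.

For rational 0<c<1/s, a *c-random labelling* labels the coordinates independently, using each nonzero label with probability c. Define

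$$\mathcal D(\mathbf K,c)_n=\{\mathbb E_\chi D_\chi:\ D_\chi\in\mathcal K_\chi\text{ for every }\chi\},$$

where χ is c-random. This class is closed under sections. Changing labels to 0 enlarges 𝒦_χ, so decreasing c enlarges the class.

Write 𝒟_s(c) for the class with K₁=…=K_s=Γ. In that case g_i is independent of the coordinates labelled i.

### Passing from coordinates to blocks

**Lemma 8.** *Let ν be a distribution with positive rational masses on a finite set C. When kν is integral, let τ:[k]→C be uniform among maps with letter frequencies exactly ν. There are numbers ρ_k→0 such that, for every n and every family* $(D_\chi)_{\chi\in C^n}$ *in the unit ball of a real Hilbert space,*

$$\mathbb E_\varphi\big\|\mathbb E_\tau D_{\tau\circ\varphi}-\mathbb E_{\chi\sim\nu^n}D_\chi\big\|^2\le\rho_k,$$

*where φ:[n]→[k] is a uniformly random map.*

*Proof.* Subtract the mean, so that 𝔼D_χ=0 and 𝔼‖D_χ‖²≤1. For fixed τ,τ′, the pairs (τφ(j),τ′φ(j)) are independent, with a common law $\nu_{\tau,\tau'}$ whose marginals are ν.

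The conditional expectation operator of this law fixes constants and preserves the mean-zero subspace of L²(ν). Let ρ(τ,τ′)≤1 be its norm on that subspace. Its n-th tensor power has the same norm on mean-zero functions, so

$$\mathbb E_\varphi\langle D_{\tau\circ\varphi},D_{\tau'\circ\varphi}\rangle\le\rho(\tau,\tau').$$

For independent τ,τ′, the law $\nu_{\tau,\tau'}$ tends to ν⊗ν in probability as k→∞. Take ρ_k=𝔼ρ(τ,τ′). ∎

**Lemma 9.** *Let τ be uniform among labellings of [k] with prescribed label counts, each nonzero label being used at least ck times. If D_τ∈𝒦_τ for all τ, then dist(𝔼_τD_τ,𝒟(**K**,c/2)_k)=o(1) as k→∞, uniformly in the D_τ.*

*Proof.* With probability 1−o(1), a c/2-random labelling χ uses each nonzero label at most ck times. In that event, relabel its zeros uniformly at random to reach the prescribed counts. By symmetry the resulting τ is uniform, and 𝒦_τ⊆𝒦_χ. Set D′_χ=𝔼[D_τ|χ] in that event and D′_χ=0 otherwise. Then 𝔼D′_χ=(1−o(1))𝔼D_τ. ∎

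**Lemma 10.** *If 𝒟(**K**,c/2) is flat, then 𝒟(**K**,c) is good.*

*Proof.* Let D=𝔼D_χ. Take k large with ck integral, and let b≤(1−η)n/k. Choose φ:[n]→[k] uniformly.

With probability tending to 1 as n→∞, all fibres of φ have at least b elements. In that case choose S_i uniformly among the b-subsets of φ^{-1}(i). Otherwise choose disjoint b-sets uniformly. With an independent uniform base point, this gives a uniformly random (k,b)-subspace Θ, which is 0-even even given φ.

By Lemma 8, D∘Θ is within $\sqrt{\rho_k}$ of $\mathbb E_\tau D_{\tau\circ\varphi}\circ\Theta$ in expected L¹ distance. When S_i⊆φ^{-1}(i) for all i, we have $D_{\tau\circ\varphi}\circ\Theta\in\mathcal K_\tau$. Apply Lemma 9. ∎

### Lowering the order

We use the standard box inequality, which follows from s applications of Cauchy–Schwarz. If z₁,…,z_s are independent, F is real, and each g_i is 1-bounded and does not depend on z_i, then

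$$\Big|\mathbb E\,F\prod_{i=1}^sg_i\Big|^{2^s}\le\mathbb E\prod_{\omega\in\{0,1\}^s}F(z_1^{\omega_1},\dots,z_s^{\omega_s}).\tag{1}$$

Here $z_i^0,z_i^1$ are independent copies of z_i.

**Proposition 11.** *Every 𝒟_s(c) is flat, and hence good.*

*Proof.* We induct on s, treating all c together. Goodness then follows from Lemma 10. Since 𝒟₁(c)⊆𝒟₂(c/2), we may assume s≥2.

Given χ,x,x′ and J⊆[s], let x^J agree with x′ on the coordinates whose label lies in J, and with x elsewhere. For f:Γ^n→[−1,1], put

$$D_f(x)=\mathbb E_{\chi,x'}\prod_{\emptyset\ne J\subseteq[s]}f(x^J),$$

with χ c-random and x′ uniform. Apply (1) with χ and the coordinates labelled 0 fixed, and then use convexity. This gives

$$|\langle f,D\rangle|^{2^s}\le\langle f,D_f\rangle\qquad(D\in\mathcal D_s(c)_n).\tag{2}$$

**The case s=2.** The quantity ⟨f,D_f⟩ is a three-wise correlation of f, f and f⊗f, evaluated at

$$x,\qquad x^{\{1,2\}},\qquad \big(x^{\{1\}},x^{\{2\}}\big).$$

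The one-coordinate distribution on Γ×Γ×Γ² has uniform first marginal. Its support consists of all triples (a,a′,(a′,a)) and (a,a′,(a,a′)). The graph between the first two alphabets is complete. In each of the other two graphs, (u,v) is adjacent to both u and v. So all three graphs are connected.

Suppose that ⟨f,D⟩≥η. By (2) and Theorem A, |⟨f,LP⟩|≥δ with L of degree at most r, where r≥1 and δ depend only on η,c,Γ. Halving δ, we may take L real. Since ‖L‖₂≤1,

$$\Big\|L-\frac{e^{i\theta L}-1}{i\theta}\Big\|_1\le\theta/2 .$$

Taking θ=δ shows that f has correlation at least δ²/4 with $e^{i\theta L}P$ or with P. Both lie in 𝒫^r. Proposition 7 and Lemma 5(b) show that 𝒟₂(c) is flat.

**The case s≥3.** By (2) and Lemma 5(b), it suffices to show that the class of all functions D_f is flat. Condition on B=χ^{-1}(s) and on x′, and write

$$D_f=\mathbb E_B\mathbb E_{x'}\,g_{B,x'}G_{B,x'},$$

where

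$$g_{B,x'}(x)=f\big(x^{\{s\}}\big),\qquad G_{B,x'}(x)=\mathbb E_\chi\Big[\prod_{i=1}^{s-1}\ \prod_{\min J=i}f(x^J)\ \Big|\ \chi^{-1}(s)=B\Big].$$

The function $g_{B,x'}$ does not depend on the coordinates in B. In $G_{B,x'}$, the i-th factor does not depend on the coordinates labelled i, and the labelling outside B is c/(1−c)-random. Therefore

$$\text{if }I\cap B=\emptyset,\text{ every }I\text{-section of }G_{B,x'}\text{ lies in }\mathcal D_{s-1}(c).\tag{3}$$

We verify Lemma 5(a) with 𝒞′=𝒟₂(c/2). Fix m and ε. Take M large with cM integral, and then n large. Let m functions D_f be given.

Apply Lemma 8 to the indicator of B. By Markov's inequality and the law of large numbers, there is φ:[n]→[M] whose fibres I_i all have size at least N=⌊(1−ε)n/M⌋, such that each given D_f is within ε in L² of

$$\mathbb E_T\mathbb E_{x'}\,g_{\varphi^{-1}(T),x'}\,G_{\varphi^{-1}(T),x'}.$$

Here T is a uniform cM-subset of [M]. For each f and T, sampling replaces the average over x′ by an average over R=⌈ε^{-2}⌉ values, at a further L² cost of at most ε.

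Let ℱ_i consist of the sampled functions G with i∉T. It has at most m2^M R members. By (3) and induction, Lemma 4 applies. Use it with error ε/M to obtain an O(ε)-tiling Φ of type (M,b), with b independent of the functions.

For each sampled term, g∘Φ does not depend on y_T. Also G∘Φ is within ε, in expected L¹ distance, of its average over the coordinates outside T. Hence D_f∘Φ is within O(ε), in expected L¹ distance, of a function

$$\mathbb E_T\,\frac1R\sum_{j=1}^R u_{T,j}(y_{[M]\setminus T})\,v_{T,j}(y_T)$$

whose factors take values in [−1,1]. Give T the label 1 and its complement the label 2. By Lemma 9, this function is within ε of 𝒟₂(c/2)_M when M is large. As ε is arbitrary, Lemma 5(a) applies. ∎

For H≤Γ, let Inv(H) be the class of 1-bounded functions satisfying f(xh)=f(x) for all h∈H^n. It is hereditary. These functions play the role of the insensitive sets in [Po].

**Proposition 12.** *If Inv(K₁),…,Inv(K_s) are flat, then every 𝒟(**K**,c) is flat, and hence good.*

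*Proof.* We verify Lemma 5(a) with 𝒞′=𝒟_s(c/2). Fix m,ε, take M large with cM integral, and take n large. As in the preceding proof, Lemma 8 and sampling give φ:[n]→[M], with fibres I_i of size at least ⌊(1−ε)n/M⌋, such that each of m given functions is within 2ε in L² of a function

$$\mathbb E_\tau\,\frac1R\sum_{j=1}^R\ \prod_{l=1}^sg_{\tau,j,l},\qquad R=\lceil\varepsilon^{-2}\rceil .$$

Here τ is uniform among labellings of [M] using each nonzero label exactly cM times. The function $g_{\tau,j,l}$ is K_l-invariant in every coordinate of I_i whenever τ(i)=l.

Let ℱ_i consist of the functions $g_{\tau,j,l}$ with τ(i)=l. Their I_i-sections lie in ⋃_l Inv(K_l), which is good by Lemma 6(b). Apply Lemma 4 with error ε/M.

On the resulting tiling Φ, replace each $g_{\tau,j,l}\circ\Phi$ by its average over the coordinates labelled l. This changes each product by at most sε in expected L¹ norm. By Lemma 9, the resulting function is within ε of 𝒟_s(c/2)_M. That class is flat by Proposition 11. ∎

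## 5. Proof of Theorem 3

We prove the following by downward induction on the subgroup H.

**Proposition 13.** *For every H≤Γ, the assertion of Theorem 3 about colourings holds for colourings invariant under right multiplication by H^n. Consequently Inv(H) is flat.*

The consequence follows by colouring each point with the approximate values of the m given functions. The case H=Γ is immediate. So let H be proper, and assume that Inv(K) is flat for all K⊋H. All colourings in this section are H^n-invariant, a property preserved by composition with subspaces.

Fix r and 0<ε<1/10. Fix a multiple q≥3/ε of |Γ|, and put $\eta=(\varepsilon/r)^{|\Gamma|+1}$. Call (n,d) *admissible* if

$$q\mid n,\qquad (1-2/q)n\le d\le(1-1/q)n .$$

For such a pair, divide [n] into consecutive *packets* of size q. Assign to each packet the number q−1 or q−2, with total d. Let S be the random d-set obtained by choosing, independently in each packet, a uniform subset of the assigned size.

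Let $\gamma_0=1,\gamma_1,\dots,\gamma_{h-1}$ represent the cosets γH. For a colour class A of density α, put

$$U_A(x)=\mathbb E_S\prod_{i=1}^{h-1}1_A(x\gamma_i^S).$$

A colouring F is *d-uniform* if $\|U_A-\alpha^{h-1}\|_1\le\eta$ for every colour class A. Its *energy* ℰ(F)∈[0,1] is the sum of the squared densities of its colour classes.

**Lemma 14.** *A d-uniform colouring has a 2ε-tiling by monochromatic d-lines.*

*Proof.* Weight the pair (x,S), with x uniform and S as above, by

$$W(x,S)=\sum_{A:\ \alpha\ge\varepsilon/r}\alpha^{1-h}\prod_{i=0}^{h-1}1_A(x\gamma_i^S).$$

By H^n-invariance, each product is the indicator that the whole line lies in A. So W is supported on monochromatic lines, and W(xγ^S,S)=W(x,S).

Before normalisation, a uniformly random point of the weighted line therefore has density

$$p(x)=\mathbb E_SW(x,S)=\sum_{A:\ \alpha\ge\varepsilon/r}1_A(x)\,\alpha^{1-h}U_A(x).$$

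We have $\|p-1\|_1\le\varepsilon+r(r/\varepsilon)^{h-1}\eta\le2\varepsilon$. Hence ‖p/𝔼p−1‖₁≤4ε, so the normalised distribution is 2ε-even. Also d≥(1−ε)n. ∎

**Lemma 15.** *There is δ>0 with the following property. For all k, all 0<ε′≤δ and all large multiples n of q, there is b with (1−ε′)n≤kb≤n such that the following holds. If (n,d) is admissible and F is not d-uniform, then some ε′-tiling Φ of type (k,b) satisfies*

$$\mathbb E\,\mathcal E(F\circ\Phi)\ge\mathcal E(F)+\delta .$$

*In particular, b depends on neither d nor F.*

*Proof.* List Γ∖H as β₁,…,β_s and put K_i=⟨H,β_i⟩. Each K_i strictly contains H. Put $\kappa=(\eta/h)^{2^s}$ and δ=κ²/12.

*Step 1: a large box average.* Choose a colour class A violating uniformity and put f=1_A−α. Multiply $U_A-\alpha^{h-1}$ by its sign and expand by telescoping. Some term, containing $f(x\gamma_i^S)$, has expectation at least η/h in absolute value. Take $x\gamma_i^S$ as the new variable. Since $\gamma_i^{-1}\gamma_j\notin H$ for j≠i, we obtain

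$$\Big|\mathbb E_{x,S}\,f(x)\prod_{i=1}^sw_i(x\beta_i^S)\Big|\ge\eta/h$$

for some 1-bounded w_i, where unused w_i are set equal to 1.

Distribute the packets arbitrarily among regions R₁,…,R_s. Put S_i=S∩R_i and $u=x\beta_1^{S_1}\cdots\beta_s^{S_s}$. Then u,S₁,…,S_s are independent, and u is uniform. The point $x\beta_i^S$ equals u on R_i, so in these variables it does not depend on S_i. By (1) and convexity,

$$\mathbb E\prod_{\omega\in\{0,1\}^s}f(z_1^{\omega_1},\dots,z_s^{\omega_s})\ge\kappa.\tag{4}$$

Here the pairs $(z_i^0,z_i^1)$ are independent for different i, and $z_i^t=u_{R_i}(\beta_i^{-1})^{S_i^t}$ for independent copies $S_i^0,S_i^1$ of S_i.

*Step 2: comparison with resampling along K_i.* Consider one packet of R_i, and write β=β_i and K=K_i. Let V be the space of real H^q-invariant functions on Γ^q. For G∈V define

$$TG(u)=\mathbb E_{J}\,G\big(u(\beta^{-1})^{J}\big),\qquad \Pi G(u)=\mathbb E_{\gamma\in K}\,G\big(u\gamma^{[q]}\big),$$

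where J is a uniform subset of [q] of the assigned size. On L²(Γ^q), T is a contraction and Π is an orthogonal projection.

Suppose that G∈V and ‖TG‖₂=‖G‖₂. Then all the translates averaged in TG coincide. Comparing sets J that differ by one exchange shows that G is invariant under multiplying any coordinate by β and any other by β^{-1}. Do this for the pairs of coordinates (j,q), j<q. Since β^q=1, the combined effect is multiplication by (β,…,β). As G is also H^q-invariant, ΠG=G.

Thus the nonnegative quadratic form ‖G‖₂²−‖TG‖₂² on V vanishes only where G=ΠG. By finite dimensionality it is at least c‖G−ΠG‖₂² for some rational c∈(0,1). Equivalently,

$$\|TG\|_2^2\le\langle G,((1-c)\mathrm{Id}+c\Pi)G\rangle\qquad(G\in V).\tag{5}$$

One c, depending only on Γ,H,q, works for all i and both assigned sizes. Inequalities between positive semidefinite forms are preserved by tensor products, so (5) tensorises over the packets of R_i.

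With the other pairs fixed, the average in (4) has the form $\mathbb E\,G(z_i^0)G(z_i^1)$, where G is real and H-invariant in each coordinate. This equals the squared norm of the tensor product of the operators T applied to G. So the average does not decrease if we replace the law of $(z_i^0,z_i^1)$ by the following one. The point $z_i^0$ is uniform. To obtain $z_i^1$, independently for each packet and with probability c, multiply the whole packet by one uniform element of K_i. Make this replacement successively for i=1,…,s.

*Step 3: a correlation in packet coordinates.* Average the resulting inequality over independent uniform assignments of packets to regions. Let Θ be the trivial tiling of type (n/q,q) whose blocks are the packets. We obtain

$$\mathbb E_\Theta\langle f\circ\Theta,D_\Theta\rangle\ge\kappa,\qquad D_\Theta(y)=\mathbb E_{\chi,y'}\prod_{\emptyset\ne J\subseteq[s]}f(\Theta(y^J)).\tag{6}$$

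Here χ is a c/s-random labelling of the packets. If χ(j)=i≥1, then y′_j is uniform in the coset y_jK_i, independently over j. As before, y^J uses y′ on the labels in J and y elsewhere.

Write y′_j as a fixed representative of y_jK_i times an independent uniform element of K_i. With χ and these elements fixed, the product of the factors with min J=i is K_i-invariant in each coordinate labelled i. Hence D_Θ∈𝒟(**K**,c/s).

*Step 4: the increment.* By induction and Proposition 12, the class 𝒟(**K**,c/s) is good. Lemma 6(a) gives, for each Θ, an ε′-tiling Ψ of type (k,b′) with 𝔼 osc(D_Θ∘Ψ)≤ε′. The number b′ is independent of Θ,F,d. Put Φ=Θ∘Ψ and b=qb′.

Let α_Φ be the density of A on Φ. By (6), κ≤𝔼|α_Φ−α|+3ε′, so 𝔼(α_Φ−α)²≥κ²/4. Evenness gives |𝔼α_Φ−α|≤ε′, and the same holds for every other colour class. Expanding the squares in the energy gives

$$\mathbb E\,\mathcal E(F\circ\Phi)\ge\mathcal E(F)-2\varepsilon'+\kappa^2/4\ge\mathcal E(F)+\delta.\qquad∎$$

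*Proof of Proposition 13.* Put T=⌈1/(δε)⌉ and ε′=min(δ,1/(qT)). Set n_T=q. Choose multiples $n_{T-1},\dots,n_0$ of q in this order, so that Lemma 15 applies with $(n,k)=(n_{t-1},n_t)$. Let b_t be the resulting block size. Any sufficiently large multiple of q can serve as n₀. Define

$$d_t=(q-1)\,b_{t+1}\cdots b_T .$$

We have $(1-T\varepsilon')n_t\le q\,b_{t+1}\cdots b_T\le n_t$, so every (n_t,d_t) is admissible. Moreover b₁⋯b_t d_t=d₀ for every t. None of these numbers depends on the colouring.

Given a colouring F₀ of $\Gamma^{n_0}$, define random colourings F_t of $\Gamma^{n_t}$ recursively. If F_t is not d_t-uniform, compose it with the tiling from Lemma 15. Otherwise compose it with a trivial tiling of the same type, which does not decrease the expected energy, by convexity.

Let p_t be the probability that F_t is not d_t-uniform. Then

$$\mathbb E\,\mathcal E(F_{t+1})\ge\mathbb E\,\mathcal E(F_t)+\delta p_t .$$

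Energies lie in [0,1], so p_t≤ε for some t<T.

Compose the first t tilings. Follow them by the tiling of Lemma 14 when F_t is d_t-uniform, and by a trivial tiling of type (1,d_t) otherwise. The result is a 3ε-tiling by d₀-lines, and its line is monochromatic with probability at least 1−ε.

If the dimension is not a multiple of q, first fix fewer than q coordinates uniformly at random. Rescaling ε completes the induction. ∎

Taking H={1} proves the first assertion of Theorem 3. For the second, colour by membership in a set A of density greater than 2ε. The random point of the line lies in A with probability greater than ε. So with positive probability the line is monochromatic and lies in A. ∎

## 6. Proof of Theorem 1

We repeatedly use the fact that a [0,1]-valued random variable of mean at least δ is at least δ/2 with probability at least δ/2. Write Δ_π for the law of (a,…,a) with a∼π.

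**Lemma 16.** *Let ν be a distribution on Ω^ℓ with rational masses and equal marginals π, and let 0<θ<1. Then μ=θΔ_π+(1−θ)ν is same-set hitting.*

*Proof.* Write ν as the uniform distribution on a list of N tuples, with repetitions allowed. Since the marginals are equal, there are p:[N]→Ω and permutations σ₁,…,σ_ℓ of [N] such that the u-th tuple is (p(σ₁u),…,p(σ_ℓu)).

Let Γ be the symmetric group on [N]. Put ψ(g)=p(g^{-1}(1)) and γ_i=σ_i^{-1}. For uniform g∈Γ,

$$\psi(g)\sim\pi,\qquad(\psi(g\gamma_1),\dots,\psi(g\gamma_\ell))\sim\nu.\tag{7}$$

Fix δ>0. By Theorem 3 there are k and d≥(1−θ)k such that every subset of Γ^k of density at least δ/4 contains a d-line. We now average in the manner of Varnavides.

Let n be arbitrary. Choose the values φ(j)∈{0,…,k}, j∈[n], independently, taking each nonzero value with probability (1−θ)/d. This is possible because d≥(1−θ)k. Choose a∈Γ^n uniformly and independently. With y₀=1, define a random map Z:Γ^k→Ω^n by

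$$Z(y)_j=\psi(a_jy_{\varphi(j)}).$$

Each Z(y) has law π^n. For every fixed y and every S⊆[k] of size d, the event φ(j)∈S has probability exactly 1−θ. So (7) gives

$$\big(Z(y\gamma_1^S),\dots,Z(y\gamma_\ell^S)\big)\sim\mu^n.\tag{8}$$

Suppose that $\mathbb E_{\pi^n}f\ge\delta$, and put A={f≥δ/2}. With probability at least δ/4, the set Z^{-1}(A) has density at least δ/4, and so contains a d-line. There are at most (2|Γ|)^k pairs (y,S). The union bound and (8) give

$$\mathbb E_{\mu^n}\prod_if(X^i)\ \ge\ \Big(\frac\delta2\Big)^{\ell}\frac{\delta}{4(2|\Gamma|)^k}.$$

This bound does not depend on n. ∎

**Lemma 17.** *A finite mixture of same-set hitting distributions on Ω^ℓ, each with equal marginals, is same-set hitting.*

*Proof.* It suffices to mix two distributions μ₁,μ₂. Let c₁(·),c₂(·) be their hitting bounds. We may assume c_i(t)≤t^ℓ, so that the bounds also hold in dimension zero.

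Let f have mean at least δ under the marginal of the mixture. Condition on which coordinates use μ₁ and which use μ₂. With probability at least δ/2, the conditional mean of f is at least δ/2. Fix such a choice. Write f=f(x,y) accordingly, and let (X^i) and (Y^i) be the two independent families of sample points.

Put g_X(y)=∏_i f(X^i,y). A set of y of measure at least δ/4 satisfies 𝔼_x f(x,y)≥δ/4. Hence

$$\mathbb E_{X,y}\,g_X(y)\ge\delta':=(\delta/4)\,c_1(\delta/4).$$

With probability at least δ′/2 over X, the function g_X has mean at least δ′/2. Since 0≤f≤1,

$$\mathbb E\prod_if(X^i,Y^i)\ge\mathbb E\prod_jg_X(Y^j)\ge(\delta'/2)\,c_2(\delta'/2).$$

Undoing the conditioning costs a further factor δ/2. ∎

*Proof of Theorem 1.* Necessity was noted in the introduction. If the diagonal masses are positive, then for small θ>0 we can write μ=θΔ_π+(1−θ)ν, where all marginals of ν equal π.

The distributions on Ω^ℓ with equal marginals form a polytope with rational vertices. So ν=∑_a p_aν_a is a finite mixture of rational distributions ν_a, each with equal marginals π_a. Then

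$$\mu=\sum_ap_a\big(\theta\Delta_{\pi_a}+(1-\theta)\nu_a\big),$$

and Lemmas 16 and 17 complete the proof. ∎

## 7. Two further consequences

The first extends Theorem 1 to different functions. It is a qualitative reverse hypercontractive inequality for any number of variables and arbitrary supports.

**Corollary 18.** *Let λ and μ be distributions on a finite product Ω₁×…×Ω_ℓ with the same one-variable marginals, and with supp λ⊆supp μ. For every δ>0 there is c>0 such that, for all n and all f_i:Ω_i^n→[0,1],*

$$\mathbb E_{\lambda^n}\prod_if_i(X^i)\ge\delta\quad\Longrightarrow\quad\mathbb E_{\mu^n}\prod_if_i(X^i)\ge c .$$

*Proof.* Write μ=θλ+(1−θ)μ′ with 0<θ<1. Sample e₁,…,e_ℓ∈supp λ as follows. With probability θ, they all equal one sample of λ. Otherwise sample x∼μ′, and draw each e_i from λ conditioned on having i-th component x^i.

Each e_i has law λ, the diagonal masses are positive, and $(e_1^1,\dots,e_\ell^\ell)\sim\mu$. Apply Theorem 1 to F(e)=∏_i f_i(e^i) on (supp λ)^n, and use $\prod_iF(e_i)\le\prod_if_i(e_i^i)$. ∎

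A finite Euclidean set is *transitive* if its isometry group acts transitively on it. Kříž [Kr] proved that such a set is Ramsey when a solvable group acts transitively. The solvability hypothesis was recently removed in [OAI]; a proof is also announced in [Pa2]. These are colouring statements. In the solvable case, Pálvölgyi [Pa1] proved the colouring statement on spheres of any radius exceeding the circumradius, and asked for a density version. Theorem 3 gives one for all transitive sets.

**Corollary 19.** *Let X be a finite transitive set of circumradius ρ, and let R>ρ and δ>0. Some sphere of radius R contains a finite set W such that every subset of W of size at least δ|W| contains a congruent copy of X.*

*Proof.* Centre X at the origin. Let Γ be its isometry group within its span, and fix x₀∈X. By Theorem 3, choose n,d such that $\rho\sqrt{n/d}\le R$ and every subset of Γ^n of density at least δ contains a d-line.

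The map $g\mapsto d^{-1/2}(g_1x_0,\dots,g_nx_0)$ sends Γ^n onto $W=d^{-1/2}X^n$ with fibres of equal size. It sends each d-line onto a congruent copy of X. The set W lies on a sphere of radius $\rho\sqrt{n/d}$, and appending a constant coordinate makes the radius R. ∎

By averaging over rotations, every measurable subset of relative measure at least δ of a sufficiently high-dimensional sphere of radius R also contains a congruent copy of X.
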